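# On the Complexity of Ordering Problems with a Promise

Claude

*Autonomous unpublished manuscript*

## Abstract

An ordering problem asks for an arrangement of variables on a line in which each given tuple appears in a permitted relative order. Betweenness and Cyclic Ordering are the classical examples, and a theorem of Bodirsky and Kára [J. ACM 2010] determines which such problems are tractable. In the *promise* version, the input is guaranteed to have a solution under strong constraints, and we only need to meet weaker ones. We classify all of these promise problems. The strong constraints may be any sets of permutations, of any arity, and the weak constraints may also allow ties. Our results are as follows.

- Every promise ordering problem is solvable in linear time or is NP-hard. The linear time cases are those solved by a constant assignment, by one of two greedy orders, or by the reverse of one of these orders.
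- In every other case, the problem stays NP-hard when the promised solution uses a constant number of values and a small constant fraction of the weak constraints may be violated.
- For example, fix any $t\ge2$. Given clauses of $t$ comparisons each, it is NP-hard to satisfy one comparison per clause, even if some order satisfies at least $t-1$ per clause.

The hardness proof starts from ordinary Label Cover and uses no conjecture.

## 1 Introduction

Cyclic Ordering [12] and Betweenness [20] were shown to be NP-complete in the 1970s. Three decades later, Bodirsky and Kára [6] proved that every constraint satisfaction problem (CSP) definable from the order of the rationals is in P or is NP-complete. These are called *temporal* CSPs. Those whose constraints allow no ties are called *ordering* CSPs.

One response to hardness is to satisfy as many constraints as possible. Chor and Sudan [10] satisfy half of the constraints of a satisfiable Betweenness instance. Makarychev [16, 17] obtains this guarantee, and guarantees for many other ordering CSPs, by first solving a greedy relaxation. Strong inapproximability results were proved by Guruswami *et al.* [13], from Unique Games, and by Austrin *et al.* [3]. These two results concern instances that are only nearly satisfiable.

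Another response is to satisfy every constraint in a weakened form. This gives a *promise* CSP [2, 5, 9]. Here the Bodirsky–Kára theorem does not determine the complexity, since a promise problem can be easy when both its strong and weak versions are NP-hard. Most work on promise CSPs treats finite domains. Banakh, Barsukov and Nakajima [4] recently gave a conditional dichotomy for an infinite-domain family defined by monochromatic cliques. Closest to our setting, Mottet [19] studied promise problems with a finite strong side and a temporal weak side, and left their classification open.

We give the classification when the weak side is any temporal CSP and the strong side is any ordering CSP. It also applies when the strong side is restricted to a sufficiently large finite set of values. To our knowledge, no such dichotomy was known even with ties forbidden on both sides.

### 1.1 Patterns and Relaxations

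A *weak order* is a total preorder, that is, a linear order with ties allowed. A *pattern* of arity $k$ is a weak order on $[k]=\{1,\dots,k\}$. Every $k$-tuple from a weakly ordered set has a pattern. A pattern is *strict* if it has no ties, and *constant* if all positions are tied. A bar denotes reversal, of a pattern or of each pattern in a set.

**Definition 1.** Let $P$ be a nonempty set of strict patterns of arity $k$.

- $P^L$ is the set of strict patterns $\alpha$ such that, for each $r\in[k]$, some pattern of $P$ puts $r$ before all positions that follow $r$ in $\alpha$.
- $P^R$ is the set of strict patterns $\beta$ such that, for each $r\in[k]$, some pattern of $P$ puts $r$ after all positions that precede $r$ in $\beta$.

Both sets contain $P$. They are the $L$- and $R$-relaxations of [17]. For Betweenness, $P^L$ says that the middle variable is not first, and $P^R$ says that it is not last.

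### 1.2 Problem Definitions

A *template* $\Gamma$ is a finite list of pairs $(P,S)$. In each pair, $P$ is a nonempty set of strict patterns and $S$ is a set of patterns of the same arity. An *instance* is a set of variables with a list of constraints. A constraint consists of a pair $(P,S)$ and a tuple of variables of that arity.

An assignment of rationals to the variables is a *strong solution* if the pattern of every constraint lies in its $P$. It is a *weak solution* if the pattern of every constraint lies in its $S$. As usual, we consider only templates for which a strong solution implies the existence of a weak one. This holds, for example, if $P\subseteq S$ in every pair.

**Problem 1 (Promise Ordering, $\mathrm{PO}(\Gamma)$).** Answer YES if the given instance has a strong solution, and NO if it has no weak solution.

**Problem 2 (Search version).** Given an instance that has a strong solution, find a weak solution.

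### 1.3 Our Contribution

Call $\Gamma$ *easy* if one of the following five conditions holds for all of its pairs simultaneously:

$$\text{(0) } S\text{ contains the constant pattern},\quad \text{(1) } P^L\subseteq S,\quad \text{(2) } \overline{P^L}\subseteq S,\quad \text{(3) } P^R\subseteq S,\quad \text{(4) } \overline{P^R}\subseteq S.$$

**Theorem 2.** *If $\Gamma$ is easy, then $\mathrm{PO}(\Gamma)$ and its search version can be solved in linear time. Otherwise there are constants $m$ and $\delta>0$ for which it is NP-hard to distinguish between the following cases:*

- *there is a strong solution with values in $[m]$;*
- *every assignment violates at least a $\delta$ fraction of the weak constraints.*

Taking $S=P$ recovers the dichotomy of [6] for ordering CSPs. The theorem also covers very large gaps between the two sides.

**Corollary 3.** *For all fixed $t\ge2$ and $k\ge3$, it is NP-hard to find a linear order of each of the following kinds.*

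1. *One that satisfies a comparison in every clause, given clauses of $t$ comparisons such that some order satisfies at least $t-1$ in each.*
2. *One in which no tuple is decreasing, given $k$-tuples that some order makes all cyclically increasing.*
3. *One in which the first variable of each tuple is neither its minimum nor its maximum, given $(2t+1)$-tuples such that some order makes the first variable the median of each.*

*Proof.* In the first two cases, every position is first in some pattern of $P$ and last in another. Hence $P^L$ and $P^R$ contain all strict patterns. In the third case, position 1 is last in some pattern of $P^L$ and first in some pattern of $P^R$. None of these templates is easy. ∎

The first item contrasts with Boolean clauses, where a promise that half of the literals in each clause can be made true already gives a polynomial time algorithm [2].

The proof is organized as follows.

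- Section 2 gives the algorithm. It is the known greedy method [6, 16, 17], and our contribution is that it solves every tractable nonconstant case, up to reversal, unless P = NP.
- Section 3 gives the reduction from Label Cover.
- Section 4 proves soundness. We find a small *certificate* in each table of the reduction and show that the certificates of neighboring tables must meet.
- The appendices prove the three structural lemmas used in Section 4. The main combinatorial argument is in Appendix B.

Decoding tables into short lists is standard for promise CSPs [2, 5, 9], and our certificates play the role of the fixing sets in [9]. Hiding the tested coordinate among many others comes from smooth Label Cover [15]. Using Ramsey's theorem to make a table invariant is the method of canonical functions [7].

## 2 Easy Templates in Linear Time

Under condition (0), give all variables the same value.

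Under condition (1), build a linear order from left to right. A constraint *blocks* one of its unplaced variables $z$ if no pattern of its $P$ puts $z$ before all of its other unplaced variables. Repeatedly append a variable that no constraint blocks.

If a strong solution exists, then an unplaced variable of least value in that solution is never blocked. The procedure therefore finishes, and by Definition 1 every constraint receives a pattern in $P^L$. We maintain, for each variable, the number of constraints that block it. Each constraint is updated a constant number of times, so the time is linear.

Under condition (2), reverse the output. Conditions (3) and (4) are symmetric. For the decision problem, answer YES exactly when the procedure returns a weak solution.

## 3 NP-hardness of All Other Templates

**Theorem 4.** *Let $P$ be a nonempty set of strict patterns of arity $k\ge2$, and let $\alpha\in P^L$ and $\beta\in P^R$. Call $\alpha,\bar\alpha,\beta,\bar\beta$ and the constant pattern* bad. *There are constants $m$ and $\delta>0$, and a polynomial time reduction from an NP-hard problem to lists of $k$-tuples of variables, such that:*

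- *in the YES case, some assignment with values in $[m]$ gives every tuple a pattern in $P$;*
- *in the NO case, every assignment gives a bad pattern to at least a $\delta$ fraction of the tuples.*

To deduce Theorem 2, suppose that $\Gamma$ is not easy. For $i=0,\dots,4$, choose a pair $(P_i,S_i)$ that fails condition $(i)$. Choose $\alpha_i\in P_i^L$ and $\beta_i\in P_i^R$ for all $i$, so that
$$\alpha_1\notin S_1,\qquad \bar\alpha_2\notin S_2,\qquad \beta_3\notin S_3,\qquad \bar\beta_4\notin S_4.$$
Place the five pairs on disjoint blocks of positions. Let $P$ consist of the strict patterns whose restriction to block $i$ lies in $P_i$ for every $i$. The concatenation $\alpha$ of the $\alpha_i$ lies in $P^L$, and the concatenation $\beta$ of the $\beta_i$ lies in $P^R$.

Apply Theorem 4 and split each tuple into its five constraints. A bad pattern violates the weak form of at least one of them. This proves Theorem 2, with $\delta/5$ in place of $\delta$.

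For the rest of the paper, $P,\alpha,\beta$ are fixed. After renaming positions, we assume that $P$ contains the *increasing* pattern $1<2<\dots<k$. Put $\ell=k^2$.

### 3.1 The Label Cover Problem

An instance of Label Cover is a bipartite multigraph $(U,V,E)$, regular on each side, with a map $\pi_e:\Sigma\to\Sigma$ for each edge. A labeling $a:U\cup V\to\Sigma$ satisfies $e=(u,v)$ if $\pi_e(a(v))=a(u)$.

For every $\varepsilon>0$ there is a finite $\Sigma$ for which it is NP-hard to distinguish instances where all edges can be satisfied from instances where at most an $\varepsilon$ fraction can [1, 11, 21].

### 3.2 Reduction from Label Cover to Promise Ordering

Lemma 8 below provides a constant $H\ge1$ that depends only on $P,\alpha,\beta$. Set
$$K=\ell(H+1)^{\ell+1},\qquad M=8KH,\qquad \varepsilon=\frac1{8K^2H^2}.$$
Take the alphabet $\Sigma$ for this $\varepsilon$, and put $\Lambda=\Sigma^M$. From now on a *label* is an element of $\Lambda$. The constant $m\ge k$ is chosen last, in Lemma 10.

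A *star system* is a list of maps $p_1,\dots,p_K:\Lambda\to\Lambda$ for which there is a coordinate $j\in[M]$ such that every $p_t$ leaves all coordinates other than $j$ unchanged. Given a star system, consider a tuple $((t_1,x^1),\dots,(t_k,x^k))$ with $t_r\in[K]$ and $x^r:\Lambda\to\mathbb Q$. It is *valid* if
$$\big(x^1(\lambda_{t_1}),\dots,x^k(\lambda_{t_k})\big)\text{ has a pattern in }P\quad\text{whenever}\quad p_1(\lambda_1)=\dots=p_K(\lambda_K).$$

The output is constructed as follows.

- For every $\mathbf v\in V^M$, create a *table* of variables $(\mathbf v,x)$, one for each $x\in[m]^\Lambda$.
- A *star* consists of a coordinate $j\in[M]$, vertices $v_i\in V$ for $i\ne j$, a vertex $u\in U$, and edges $e_1,\dots,e_K$ at $u$, with repetitions allowed.
- For a star, let $\mathbf v^t\in V^M$ have the $V$-end of $e_t$ in coordinate $j$ and $v_i$ in every other coordinate $i$. Let $p_t$ apply $\pi_{e_t}$ to coordinate $j$ of a label. These maps form a star system.
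- For every star and every valid tuple with entries in $[m]$, output $((\mathbf v^{t_1},x^1),\dots,(\mathbf v^{t_k},x^k))$.

There are polynomially many stars. Each contributes at most $C=(Km^{|\Lambda|})^k$ tuples, which we count with multiplicity. Set $\delta=1/(8C)$. It remains to prove the following lemma.

**Lemma 5.** *If the Label Cover instance is satisfiable, then some assignment with values in $[m]$ gives every output tuple a pattern in $P$. If some assignment gives a bad pattern to less than a $\delta$ fraction of the tuples, then some labeling satisfies more than an $\varepsilon$ fraction of the edges.*

For the first statement, take a satisfying labeling $a$ and give $(\mathbf v,x)$ the value $x(a(\mathbf v))$, where $a$ is applied coordinatewise. In any star, the labels $\lambda_t=a(\mathbf v^t)$ have equal images $p_t(\lambda_t)$. Validity then gives the claim. The second statement is proved in the next section.

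## 4 The Reduction is Sound

An assignment induces a weak order on $[m]^\Lambda$ for each table, and on $[K]\times[m]^\Lambda$ for each star. We first study such orders with $[m]$ replaced by $\mathbb Q$ or $\mathbb N$.

The *column* of maps $x^1,\dots,x^k$ at a label $\lambda$ is $(x^1(\lambda),\dots,x^k(\lambda))$. We use two definitions.

- A weak order on a set of maps $\Lambda\to\mathbb Q$ is *safe* if it never gives a bad pattern to $k$ maps whose columns all have patterns in $P$.
- Given a star system, a weak order on a set of pairs $(t,x)$ is *clean* if it gives no valid tuple a bad pattern.

The $t$-th *part* of an order on pairs is its restriction to the pairs with first entry $t$. Every part of a clean order is safe.

### 4.1 Leaders

A *point* is an injective map $\Lambda\to\mathbb Q$. Its *shape* is the linear order that it induces on $\Lambda$. Let $\mathcal X$ be the set of points.

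A weak order on $[K]\times\mathcal X$ is *invariant* if it is preserved when an order automorphism of $\mathbb Q$ is applied to all entries. An *orbit* consists of all pairs $(t,x)$ with a given $t$ and a given shape. The same terms apply to orders on $\mathcal X$, by taking $K=1$.

**Lemma 6.** *Let $\Lambda$ be any nonempty finite set and let $K\ge1$. Let $\preceq$ be an invariant weak order on $[K]\times\mathcal X$ whose parts are safe. Then each orbit has a* leader *$d\in\Lambda$ and a* sign *$s\in\{-1,1\}$, both determined by the restriction of $\preceq$ to that orbit. Moreover, the orbits can be partitioned into linearly ordered* bands *with the following properties.*

1. *All orbits in a band have the same sign.*
2. *Define the* rank *of $(t,x)$ to be the pair $(\text{its band},\ s\cdot x(d))$, and order ranks lexicographically. An element of smaller rank is strictly smaller under $\preceq$.*

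The proof is in Appendix A. For a linear order on a single orbit, this is the rational domination lemma found in [8].

If the order is clean, then there are fewer than $k$ bands. Otherwise, choose $k$ orbits from different bands and number them so that their bands have pattern $\alpha$. From the $r$-th orbit, choose an element with all entries in the interval $(r,r+1)$. The resulting tuple is valid and has the bad pattern $\alpha$.

### 4.2 Certificates

A *size function* assigns a nonnegative integer $\|Z\|$ to each $Z\subseteq\Lambda$. It must be monotone and subadditive, with $\|\emptyset\|=0$ and with singletons of size at most 1.

On $\Lambda=\Sigma^M$ we use the following one. Let $\|Z\|$ be the least $h$ such that, after deleting some set of at most $h$ coordinates, the members of $Z$ give at most $h$ different strings. Deleting coordinate $j$ as well shows that every star system satisfies
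$$\|p_t^{-1}(p_{t'}(Z))\|\le\|Z\|+1.\tag{1}$$

Now fix a safe invariant weak order on $\mathcal X$. Each shape has a leader. The *prefix* of a shape is the set consisting of its leader and all labels before it.

**Definition 7.** Let $h_0\le h_1\le\dots\le h_\ell$ be nonnegative integers. A set $F\subseteq\Lambda$ is a *certificate* with these parameters if $\|F\|\le h_0$ and the following holds for every $i\in[\ell]$. Whenever $F,Z,X$ are pairwise disjoint and $\|Z\|,\|X\|\le\ell(h_{i-1}+1)$, there is a shape whose leader lies in $F$ and whose prefix $Y$ satisfies
$$Z\subseteq Y,\qquad Y\cap X=\emptyset,\qquad\|Y\|\le h_i.$$

Informally, we can keep the leader in $F$ while placing a prescribed small set below it and another above it.

**Lemma 8.** *There is a constant $H\ge1$, depending only on $P,\alpha,\beta$, with the following property. For every nonempty finite $\Lambda$ and every size function, every safe invariant weak order on $\mathcal X$ has a certificate with all parameters at most $H$.*

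The proof is in Appendix B. It is the only place where we use that $\alpha\in P^L$ and $\beta\in P^R$.

### 4.3 Certificates in a Star Must Meet

Let $f$ be a weak order on $\mathbb N^\Lambda$. Call an infinite set $T\subseteq\mathbb N$ *homogeneous* if the comparison of two injective maps $x,y:\Lambda\to T$ depends only on the relative order of their $2|\Lambda|$ entries. Such a set exists by Ramsey's theorem.

Every finite set of rationals embeds in $T$ as an ordered set. Hence $T$ defines an invariant weak order on $\mathcal X$, which we call a *type* of $f$. If $f$ is safe, so are its types.

There are only finitely many invariant weak orders on $\mathcal X$. List them in a fixed order, and fix a certificate from Lemma 8 for each safe one. Let $\tau(f)$ be the first type of $f$ on the list. Let $F(f)$ be its certificate, or $\emptyset$ if $\tau(f)$ is not safe. In both cases $\|F(f)\|\le H$.

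**Lemma 9.** *Take any star system and any clean weak order on $[K]\times\mathbb N^\Lambda$, with parts $f_1,\dots,f_K$. Then $p_t(F(f_t))\cap p_{t'}(F(f_{t'}))\ne\emptyset$ for some $t\ne t'$.*

*Proof.* We first pass to an invariant order. Let $T_t$ be a homogeneous set for $f_t$ that gives the type $\tau(f_t)$. These sets are infinite, so there are maps $g_t:\mathbb N\to T_t$ with $g_t(i)<g_{t'}(i')$ for all $t,t'$ and all $i<i'$.

Pull the given order back along $(t,x)\mapsto(t,g_t\circ x)$. This map preserves strict inequalities between entries, so it takes valid tuples to valid tuples. The new order is therefore clean. Applying Ramsey's theorem to all of its parts together gives a clean invariant weak order on $[K]\times\mathcal X$ whose $t$-th part is $\tau(f_t)$.

Write $F_t=F(f_t)$, and suppose that the sets $p_t(F_t)$ are pairwise disjoint. By the choice of $K$, some $\ell$ of the certificates have the same parameters $h_0,\dots,h_\ell$. Renumber so that they are $F_1,\dots,F_\ell$.

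For $t=\ell,\ell-1,\dots,1$, we choose a shape in part $t$, with leader $c_t\in F_t$ and prefix $Y_t$. To do so, apply Definition 7 with $i=\ell-t+1$ to
$$Z_t=\bigcup_{t<t'\le\ell}p_t^{-1}(p_{t'}(Y_{t'})),\qquad X_t=\bigcup_{t'<t}p_t^{-1}(p_{t'}(F_{t'})).$$
We check that the definition applies.

- For $t'>t$ we have $\|Y_{t'}\|\le h_{\ell-t}$. By (1), both $Z_t$ and $X_t$ have size at most $\ell(h_{\ell-t}+1)$.
- The sets $F_t$ and $X_t$ are disjoint by our supposition.
- For $t'>t$, the prefix $Y_{t'}$ avoids $X_{t'}$. Hence $p_{t'}(Y_{t'})$ misses $p_{t''}(F_{t''})$ for all $t''\le t$. It follows that $Z_t$ misses $F_t\cup X_t$.

In particular, $Z_t\subseteq Y_t\setminus\{c_t\}$. Choose a point $x^t$ of the selected shape that maps
$$Y_t\setminus\{c_t\}\text{ into }(t-\ell-1,\ t-\ell),\qquad c_t\text{ into }(0,1),\qquad\Lambda\setminus Y_t\text{ into }(t,\ t+1).$$

Let $t<t'$ and $p_t(\lambda)=p_{t'}(\lambda')$. If $\lambda'\in Y_{t'}$, then $\lambda\in Z_t$, so $x^t(\lambda)$ is below every entry of $x^{t'}$. If $\lambda'\notin Y_{t'}$, then $x^{t'}(\lambda')$ is above every entry of $x^t$. In both cases $x^t(\lambda)<x^{t'}(\lambda')$. Thus any $k$ of the pairs $(t,x^t)$, listed by increasing $t$, form a valid tuple. This holds however we choose the values $x^t(c_t)\in(0,1)$.

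There are fewer than $k$ bands and $\ell=k^2$ pairs, so some $k$ pairs share a band. Choose their values $x^t(c_t)$ so that their ranks have pattern $\alpha$. This contradicts cleanness. ∎

The choice of $F(f)$ depends on an entire infinite table. The next lemma replaces it by a random rule for finite tables. A *rule of level $m$* is a map $\Phi$ from weak orders on $[m]^\Lambda$ to sets $Z\subseteq\Lambda$ with $\|Z\|\le H$. Given a star system, the rule *succeeds* on an order with parts $f_1,\dots,f_K$ if $p_t(\Phi(f_t))$ and $p_{t'}(\Phi(f_{t'}))$ intersect for some $t\neq t'$.

**Lemma 10.** *There are $m\ge k$ and a probability distribution on rules of level $m$ with the following property. For every star system and every clean weak order on $[K]\times[m]^\Lambda$, the random rule succeeds with probability at least $1/2$.*

The proof is in Appendix C.

### 4.4 Completing the Proof of Lemma 5

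Suppose that less than a $\delta$ fraction of the output tuples have bad patterns. Then at least $7/8$ of the stars have clean orders. By Lemma 10 and averaging, some fixed rule $\Phi$ succeeds on at least $7/16$ of the stars.

Let $F_{\mathbf v}$ be the set that $\Phi$ selects for table $\mathbf v$. Fix a set $D_{\mathbf v}$ of at most $H$ coordinates whose deletion leaves at most $H$ different strings in $F_{\mathbf v}$.

In a uniformly random star, regularity implies that each $\mathbf v^t$ is uniform on $V^M$ and independent of $j$. So the probability that $j\in D_{\mathbf v^t}$ for some $t$ is at most $KH/M=1/8$. With probability at least $5/16$, therefore, the rule succeeds and $j$ lies in none of these sets. Fix $j$ and $(v_i)_{i\ne j}$ so that this still has probability at least $5/16$.

For $v\in V$, let $\mathbf v$ be the tuple obtained by putting $v$ in coordinate $j$. If $j\notin D_{\mathbf v}$, let $L(v)\subseteq\Sigma$ be the set of $j$-th coordinates of members of $F_{\mathbf v}$. Otherwise let $L(v)=\emptyset$. In both cases $|L(v)|\le H$.

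Take a random $u\in U$ and two independent random edges $e=(u,v)$ and $e'=(u,v')$. A union bound over the pairs $t\ne t'$ gives
$$\Pr\big[\pi_e(L(v))\cap\pi_{e'}(L(v'))\ne\emptyset\big]\ge\frac5{16K^2}.$$
Assign to each $v$ a random member of $L(v)$. For each $u$, choose a random edge $e'=(u,v')$ and assign to $u$ the image under $\pi_{e'}$ of a random member of $L(v')$. Use arbitrary symbols when a list is empty. The expected fraction of satisfied edges is at least $5/(16K^2H^2)>\varepsilon$. This proves Lemma 5, and with it Theorems 4 and 2. ∎

## 5 Open Problems

- Is there a dichotomy when the strong constraints may also contain ties? Further algorithms are needed there, including linear algebra [6].
- What happens when the promised solution uses a small fixed number of values? This part of Mottet's question [19] remains open.
- How large must $m$ and $1/\delta$ be? Our constants come from compactness arguments, which give no explicit bounds.

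## References

1. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.
2. P. Austrin, V. Guruswami, J. Håstad. $(2+\varepsilon)$-Sat is NP-hard. *SIAM J. Comput.* 46, 2017.
3. P. Austrin, R. Manokaran, C. Wenner. On the NP-hardness of approximating ordering constraint satisfaction problems. arXiv:1307.5090, 2013.
4. D. Banakh, A. Barsukov, T.-V. Nakajima. Towards infinite PCSP: a dichotomy for monochromatic cliques. arXiv:2605.09815, 2026.
5. L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. *J. ACM* 68, 2021.
6. M. Bodirsky, J. Kára. The complexity of temporal constraint satisfaction problems. *J. ACM* 57, 2010.
7. M. Bodirsky, M. Pinsker. Reducts of Ramsey structures. *Contemp. Math.* 558, 2011.
8. M. Bojańczyk, S. Kiefer, N. Lhote. String-to-string interpretations with polynomial-size output. *ICALP*, 2019.
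9. J. Brakensiek, V. Guruswami. Promise constraint satisfaction: algebraic structure and a symmetric Boolean dichotomy. *SIAM J. Comput.* 50, 2021.
10. B. Chor, M. Sudan. A geometric approach to betweenness. *SIAM J. Discrete Math.* 11, 1998.
11. U. Feige. A threshold of $\ln n$ for approximating set cover. *J. ACM* 45, 1998.
12. Z. Galil, N. Megiddo. Cyclic ordering is NP-complete. *Theor. Comput. Sci.* 5, 1977.
13. V. Guruswami, J. Håstad, R. Manokaran, P. Raghavendra, M. Charikar. Beating the random ordering is hard: every ordering CSP is approximation resistant. *SIAM J. Comput.* 40, 2011.
14. A. Kechris. *Classical Descriptive Set Theory.* Springer, 1995.
15. S. Khot. Hardness results for coloring 3-colorable 3-uniform hypergraphs. *FOCS*, 2002.
16. Y. Makarychev. Simple linear time approximation algorithm for betweenness. *Oper. Res. Lett.* 40, 2012.
17. Y. Makarychev. Approximation algorithms for satisfiable and nearly satisfiable ordering CSPs. arXiv:2603.30020, 2026.
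18. K. Milliken. Ramsey's theorem with sums or unions. *J. Combin. Theory A* 18, 1975.
19. A. Mottet. Algebraic and algorithmic synergies between promise and infinite-domain CSPs. arXiv:2501.13740, 2025.
20. J. Opatrný. Total ordering problem. *SIAM J. Comput.* 8, 1979.
21. R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
22. A. Taylor. A canonical partition relation for finite subsets of $\omega$. *J. Combin. Theory A* 21, 1976.

## A Proof of Lemma 6

We suppress the part index $t$, since it is fixed within an orbit.

**One orbit.** An orbit $O$ is an open convex subset of $\mathbb Q^\Lambda$. Its elements are not all tied. Otherwise, $k$ of its points with entries in $(1,2),\dots,(k,k+1)$ would receive the constant pattern, contrary to safety.

Let $x\in O$, and let every entry of $h$ be smaller in absolute value than half of the least gap in $x$. The relative order of the entries of $x$ and $x+h$ then depends only on the sign vector of $h$. By invariance, so does their comparison under $\preceq$. For arbitrary $x,y\in O$, cut the segment from $x$ to $y$ into short equal steps. Transitivity shows that their comparison depends only on the sign vector of $y-x$.

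Thus there is a set $\mathcal C\subseteq\mathbb Q^\Lambda$, with membership determined by sign vectors, such that $x\preceq y$ exactly when $y-x\in\mathcal C$. Scaling down and using totality and transitivity shows that $\mathcal C\cup-\mathcal C=\mathbb Q^\Lambda$ and that $\mathcal C$ is closed under addition. Declaring $h$ to be at most $h'$ when $h'-h\in\mathcal C$ therefore defines a weak order.

Let $e=s\,e_d$ be greatest in this order among the signed unit vectors $\pm e_\lambda$. Then $e\pm e_\lambda\in\mathcal C$ for all $\lambda$, and in particular $e\in\mathcal C$. If $-e\in\mathcal C$, then every $\pm e_\lambda$ lies in $\mathcal C$, and all of $O$ is tied. So $-e\notin\mathcal C$.

For $\lambda\ne d$, $a>0$ and any $a'$, the vector $ae+a'e_\lambda$ lies in $\mathcal C$ because of its sign vector. Every $h$ with $s\,h(d)>0$ is a sum of such vectors and a positive multiple of $e$. Hence $h\in\mathcal C$ and $-h\notin\mathcal C$. Writing $\kappa(x)=s\,x(d)$, we have
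$$\kappa(x)<\kappa(y)\ \Longrightarrow\ x\prec y\qquad(x,y\in O).\tag{2}$$
Only one pair $(d,s)$ satisfies (2). Indeed, for a different pair $(d',s')$, a small $h$ with $s\,h(d)>0>s'h(d')$ would give contradictory comparisons.

**Two orbits.** Let $O'$ be another orbit. For $y\in O'$, put
$$\theta(y)=\sup\{\kappa(x):x\in O,\ x\preceq y\}\in[-\infty,\infty].$$
By (2), $\kappa(x)<\theta(y)$ implies $x\prec y$. Also, $\kappa(x)>\theta(y)$ implies $y\prec x$.

If $\theta(y)$ is infinite for some $y$, then by invariance one orbit lies entirely below the other.

Otherwise, the real number $s\,\theta(y)$ is fixed by the extension to $\mathbb R$ of every automorphism of $\mathbb Q$ that fixes the entries of $y$. It must therefore be an entry $y(d')$. By invariance, the same $d'$ works for all $y\in O'$. If $\theta(y)<\theta(y')$, then a point $x\in O$ with $\kappa(x)$ strictly between them gives $y\prec x\prec y'$. By uniqueness, $O'$ has leader $d'$ and sign $s$. Thus (2) holds on $O\cup O'$, where each orbit uses its own $\kappa$. In this case call the orbits *interleaved*. Every orbit is interleaved with itself.

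Inserting an element of the middle orbit shows that interleaving is transitive. Let the bands be its equivalence classes. If an orbit lies entirely below or above another, then so does every orbit interleaved with it. The bands are therefore linearly ordered, and both properties follow. ∎

## B Proof of Lemma 8

### B.1 Legal Families

Call a subset of $[k]$ *admissible* if it is an initial segment of a pattern in $P$. Definition 1 provides the following sets for each $r\in[k]$.

- There is an admissible set $A_r$ that contains $r$ and otherwise contains only positions preceding $r$ in $\alpha$.
- There is a set $B_r$, with admissible complement, that contains $r$ and otherwise contains only positions following $r$ in $\beta$.

The sets $\{1,\dots,r\}$ are also admissible. Call points $x^1,\dots,x^k$ a *legal family* if each column takes at most two values and the positions holding its least value form an admissible set.

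**Observation 11.** *In a safe invariant order, the ranks of a legal family cannot have pattern $\alpha$, $\bar\alpha$, $\beta$ or $\bar\beta$.*

*Proof.* For each label $\lambda$, take a pattern of $P$ that witnesses admissibility for its column. Add to $x^r(\lambda)$ the place of $r$ in that pattern, multiplied by a small $\eta>0$. Now all columns have patterns in $P$. The shapes and the strict inequalities between ranks are unchanged. By Lemma 6, the new points would have a bad pattern. ∎

### B.2 A Limit of Counterexamples

Suppose that Lemma 8 is false. For each $n$, choose a finite set $\Lambda_n$, a size function, and a safe invariant order that has no certificate with all parameters at most $n$.

Fix a nonprincipal ultrafilter on $\mathbb N$ and pass to the ultraproduct. Thus a label, set of labels, rational, map, point or rank now means a sequence of such objects, one for each $n$. A relation between them holds if it holds for *almost all* $n$, that is, on a set in the ultrafilter. Ranks are still linearly ordered, and Observation 11 still holds. The indices and size bounds below are ordinary integers.

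A set of labels is *small* if some integer bounds its size for almost all $n$. Singletons are small, as are subsets and finite unions of small sets.

Fix a point $b$ with positive entries. A *move* $\mu$ is an injective map from a small set of labels to the negative rationals. We say that it *lowers* these labels. The point $b[\mu]$ agrees with $\mu$ on its domain and with $b$ elsewhere.

A *condition* is a triple $(\mu,F,\theta)$. Here $F$ is a small set of *frozen* labels, $\theta\le0$ is a rational called the *floor*, and $\mu$ is a move with domain inside $F$ and values in $[\theta,0)$. A condition $(\mu',F',\theta')$ *extends* it if:

- $\mu'\supseteq\mu$, $F'\supseteq F$ and $\theta'\le\theta$; and
- every newly lowered label lies outside $F$ and receives a value below $\theta$.

Extension is reflexive and transitive. The *rank* of a condition is the rank of $b[\mu]$. A rank $\rho$ is *dense* at a condition if every extension has a further extension of rank $\rho$.

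A rank determines the entry of a point at its leader, because the band determines the sign. We call this entry the *height* of the rank.

### B.3 The Pattern $\alpha$ Forces a Dense Rank

**Claim 12.** *Every condition has an extension at which some rank is dense.*

*Proof.* Suppose that $(\mu,F,\theta)$ has no such extension. Then any of its extensions can be extended further to *exclude* a given rank, meaning that no subsequent extension has that rank. By repetition, we can exclude any finite set of ranks.

We construct moves $\nu_1,\nu_2,\dots$ with pairwise disjoint domains outside $F$. The values of each lie below $\theta$ and below those of the earlier moves. For a finite $J\subseteq\mathbb N$, put
$$\mu_J=\mu\cup\bigcup_{t\in J}\nu_t,\qquad x_J=b[\mu_J].$$
We will ensure that, for nonempty $J$ and $J'$,
$$\max J\ne\max J'\ \Longrightarrow\ x_J\text{ and }x_{J'}\text{ have different ranks}.\tag{3}$$

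Given $\nu_1,\dots,\nu_{t-1}$, start with $\nu_t$ empty. Take a small set $F'$ containing $F$ and their domains, and a floor $\theta'\le\theta$ below all their values. Process the subsets $J\subseteq[t-1]$ one at a time. For each, extend $(\mu_J\cup\nu_t,F',\theta')$ so as to exclude the ranks of all $x_{J'}$ with $J'\subseteq[t-1]$. Add the new entries to $\nu_t$, and adopt the new frozen set and floor. Later additions to $\nu_t$ only extend the condition obtained for $J$, so its exclusions persist. This proves (3).

Write $J<J'$ when $\max J<\min J'$. The Milliken–Taylor theorem [18, 22] states the following. For every finite coloring of the triples $J_1<J_2<J_3$ of nonempty finite subsets of $\mathbb N$, there is an infinite sequence $I_1<I_2<\cdots$ of nonempty finite sets such that all such triples made of finite unions of the $I_t$ have one color.

Color a triple by the pattern of the ranks of $x_{J_1},x_{J_2},x_{J_1\cup J_3}$. Merge the moves indexed by each $I_t$ into one move, and call it $\nu_t$. Property (3) persists, and now all triples have one color.

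Let $\rho(J)$ be the rank of $x_J$. By (3), $\rho(J_2)$ differs from both $\rho(J_1)$ and $\rho(J_1\cup J_3)$. Observation 11 is unaffected by reversing the order on ranks, so we may assume that $\rho(J_1)<\rho(J_2)$ whenever $J_1<J_2$. Let $J,J'$ be nonempty finite sets of even numbers. There are two cases.

**Case $\rho(J_2)<\rho(J_1\cup J_3)$ for all triples.** Suppose that $\max J<\max J'$, and let $y=\max J+1$. Then $J<\{y\}$, and $J'$ either lies above $y$ or has elements on both sides of it. Hence $\rho(J)<\rho(\{y\})<\rho(J')$.

**Case $\rho(J_1\cup J_3)<\rho(J_2)$ for all triples.** Suppose that $\min J<\min J'$, and let $y=\min J+1$. Then $\{y\}<J'$, and $J$ either lies below $y$ or has elements on both sides of it. Again $\rho(J)<\rho(\{y\})<\rho(J')$.

Choose distinct even numbers $n_r$ for $r\in[k]$. Let them decrease along $\alpha$ in the first case and increase along $\alpha$ in the second. Put
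$$J^{i}=\{n_r:i\in A_r\}\qquad(i\in[k]).$$
Then $n_i$ is the maximum of $J^i$ in the first case and its minimum in the second. The ranks of $x_{J^1},\dots,x_{J^k}$ therefore have pattern $\alpha$ or $\bar\alpha$.

A label in the domain of $\nu_{n_r}$ is lowered in exactly the points indexed by $A_r$. All other columns are constant. The family is legal, which contradicts Observation 11. ∎

### B.4 A Lowered Leader Gives a Certificate

**Claim 13.** *If $\rho$ is dense at $(\mu,F,\theta)$, then its height is $b(c)$ for some $c\in F\setminus\operatorname{dom}\mu$.*

*Proof.* Let $z$ be the height. If $z>0$, then $z=b(c)$ for a label $c\notin\operatorname{dom}\mu$. This label is frozen, since otherwise lowering it would exclude $\rho$. No entry is zero, so it remains to rule out $z<0$.

Suppose that $z<0$. The condition $(\mu,F,\min(\theta,z))$ has an extension of rank $\rho$, and every new value in that extension is below $z$. Hence $z=\mu(c)$ for some $c\in F$. Every extension of $(\mu,F,\theta)$ with rank $\rho$ therefore has leader $c$.

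Take small sets $Z,X$ with $F,Z,X$ pairwise disjoint. Extend the condition by lowering $Z$ and freezing $Z\cup X$, and then extend it to rank $\rho$. The resulting shape has leader $c$. Its prefix contains $Z$ and consists only of lowered labels. Thus the prefix is small and avoids $X$.

We next make the bound on the prefix uniform. Let $(F_n)$ be a sequence representing $F$, and fix an integer $g$. In the $n$-th counterexample, consider all pairs $Z_n,X_n$ of size at most $g$ with $F_n,Z_n,X_n$ pairwise disjoint. The *cost* of a pair is the least size of a prefix that contains $Z_n$, avoids $X_n$, and belongs to a shape with leader in $F_n$. The cost is infinite if there is no such prefix.

Choose a pair of greatest cost for each $n$. These pairs define small sets $Z,X$, to which the preceding argument applies. So there is an integer $G(g)$ such that, for almost all $n$, every pair has cost at most $G(g)$.

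Let $h_0$ bound $\|F_n\|$ for almost all $n$, and put
$$h_i=\max\{h_{i-1},\ G(\ell(h_{i-1}+1))\}\qquad(i\in[\ell]).$$
For almost all $n$, the set $F_n$ is a certificate with these parameters. Taking such an $n\ge h_\ell$ contradicts the choice of the counterexamples. ∎

### B.5 The Pattern $\beta$ Gives a Contradiction

We construct conditions $q_t=(\mu_t,F_t,\theta_t)$ with dense ranks $\rho_t$. Claim 12 provides $q_1$. Given $q_t$, let $Q_t=F_t\setminus\operatorname{dom}\mu_t$. Lower all labels of $Q_t$ to distinct values in $[\theta_t-1,\theta_t)$, and decrease the floor by 1. This gives a condition, although not an extension of $q_t$. Apply Claim 12 to it to obtain $q_{t+1}$.

Since $F_t\subseteq\operatorname{dom}\mu_{t+1}$, the set $Q_{t'}$ is disjoint from $F_t$ whenever $t'>t$. By Claim 13, the height of $\rho_t$ lies in $b(Q_t)$. The ranks $\rho_t$ are therefore distinct, and so they have a monotone subsequence of length $k$. Name its indices $t_r$, for $r\in[k]$, so that they decrease along $\beta$. Then $(\rho_{t_1},\dots,\rho_{t_k})$ has pattern $\beta$ or $\bar\beta$.

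Take $N$ larger than every $t_r$. For $i\in[k]$, obtain $\mu^i$ from $\mu_N$ by removing from its domain every $Q_{t_r}$ with $i\in B_r$. This removes $Q_{t_i}$, and otherwise removes only sets $Q_t$ with $t>t_i$. Consequently $(\mu^i,F_N,\theta_N)$ extends $q_{t_i}$.

Start with an empty move $\nu$, frozen set $F=F_N$ and floor $\theta=\theta_N$. For $i=k,k-1,\dots,1$, do the following.

- The condition $(\mu^i\cup\nu,F,\theta)$ extends $q_{t_i}$. Use density to extend it to a condition of rank $\rho_{t_i}$, and let $x^i$ be the point of that condition.
- Add the new entries to $\nu$, and adopt the new frozen set and floor.

Now consider the columns of $x^1,\dots,x^k$. A label in $Q_{t_r}$ is lowered in exactly the points outside $B_r$. A label added to $\nu$ at step $i$ is lowered in exactly the points $1,\dots,i$. In both cases it has the same negative value wherever it is lowered. All other columns are constant.

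The family is therefore legal, and its ranks have pattern $\beta$ or $\bar\beta$. This contradicts Observation 11 and proves Lemma 8. ∎

## C Proof of Lemma 10

Let $\Omega_m$ be the finite set of pairs consisting of a star system and a clean weak order on $[K]\times[m]^\Lambda$. Restriction maps $\Omega_{m+1}$ to $\Omega_m$. The inverse limit $\Omega$ is the compact space of such pairs with $\mathbb N$ in place of $[m]$.

Suppose that no $m\ge k$ works. By the minimax theorem for finite games, each $\Omega_m$ carries a distribution $\omega_m$ under which every rule of level $m$ succeeds with probability less than $1/2$.

By a diagonal argument, pass to a subsequence along which the restriction of $\omega_m$ to each fixed $\Omega_l$ converges. The limits are consistent, so they define a Borel probability measure $\omega$ on $\Omega$. Let $\bar\omega$ be the average of the distributions of the $K$ parts $f_1,\dots,f_K$ under $\omega$.

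We claim that the map $f\mapsto F(f)$ of Section 4.3 is measurable for the completion of $\bar\omega$. For a fixed invariant order $\tau$, the pairs $(f,T)$ such that $T$ is an infinite homogeneous set of type $\tau$ form a Borel set. Its projection, the set of $f$ having $\tau$ as a type, is analytic. Analytic sets are measurable for the completion of every Borel probability measure [14, Theorem 21.10]. The value $F(f)$ is determined by membership in finitely many such sets, which proves the claim.

Every measurable set can be approximated in measure by a set that depends on finitely many comparisons. Since $F$ takes finitely many values, there are $l$ and a rule $\Phi$ of level $l$ such that
$$\bar\omega\big\{f:\ \Phi(f|_{[l]^\Lambda})\ne F(f)\big\}<\frac1{4K}.$$
With $\omega$-probability greater than $3/4$, this rule agrees with $F$ on all $K$ parts. Whenever it does, it succeeds by Lemma 9.

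Success of $\Phi$ depends only on the restriction to $\Omega_l$. Hence $\Phi$ succeeds with probability greater than $1/2$ under $\omega_m$ for all large $m$ in the subsequence. Restricting the input makes $\Phi$ a rule of level $m$, which contradicts the choice of $\omega_m$. ∎
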